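\documentclass[11pt,a4paper]{article}
\usepackage[margin=3cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\jap}[1]{\langle #1\rangle}
\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\PL}{\mathcal{P}_\Lambda}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\title{Uniqueness and regularity of H-solutions of the Landau equation by a truncated entropy method}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We prove uniqueness for the homogeneous Landau equation in the whole class of Villani's H-solutions, assuming only integrability of the initial datum. For Coulomb interactions we reach the critical condition $\jap{v}^3f_0\in L^{3/2}$, and we obtain a stability estimate above the critical exponent. Unlike Tabary's weak-strong principle, these results require no smoothness, no lower bound and no moment beyond the energy. We also show that for very soft potentials every H-solution, whatever its initial datum, is bounded and classical at positive times. Two H-solutions can therefore only separate at time zero. The main new tool is a chain rule for truncated entropies which holds for all H-solutions despite the singularity of the kernel.
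\end{abstract}

\section{Introduction}

\subsection{Background and main results}

We study probability densities $f_t$ on $\R^3$ that evolve by the Landau equation
\begin{equation}\label{eq:landau}
\partial_tf=\nabla\cdot\int_{\R^3}a(v-v')(\nabla-\nabla')(ff')\,dv',\qquad a(z)=|z|^\gamma\left(|z|^2\Id-z\otimes z\right).
\end{equation}
Primes denote evaluation at $v'$, and $z=v-v'$ throughout. We take $\gamma\in[-3,0)$. The potential is called very soft when $\gamma\le-2$, and $\gamma=-3$ is the Coulomb case of plasma physics. With $L=z\times(\nabla-\nabla')$, the entropy and its production are
\[
H(f)=\int f\ln f,\qquad D(f)=2\iint|z|^\gamma\big|L\sqrt{ff'}\big|^2 .
\]
Let $\PL$ be the set of probability densities with $\int\jap{v}^2f\le\Lambda$ and $H(f)\le\Lambda$. For any datum in $\PL$, Villani \cite{Villani} built a global weak solution with $D(f_t)$ integrable in time. Such solutions are called H-solutions (Definition \ref{def:H}).

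Tabary \cite{Tabary} proved that an H-solution with enough moments coincides with a classical solution $g$ having the same datum, provided $\nabla\ln g$, $\partial_t\ln g$ and (for $\gamma<-2$) $\nabla^2\ln g$ obey pointwise polynomial bounds. For very soft potentials, he verified these bounds when $g_0$ lies between two multiples of one Maxwellian and $\ln g_0$ is $C^{2+\delta}$ with polynomial growth. In the Coulomb case, his stability estimate for such $g_0$ requires a moment of order above $31$ of the weak solution.

Our main result replaces these hypotheses by an integrability condition on $g_0$. We write $W_2$ for the Wasserstein distance and $H(f|g)=\int f\ln(f/g)$ for the relative entropy.

\begin{theorem}\label{thm:main}
Let $f$ and $g$ be any two H-solutions on $[0,T]$ with $f_0,g_0\in\PL$.
\begin{enumerate}
\item[(i)] (Moderately soft potentials) If $\gamma\in(-2,0)$, then $W_2(f_t,g_t)\le CW_2(f_0,g_0)$ on $[0,T]$, with $C=C(\gamma,\Lambda,T)$.
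\item[(ii)] (Very soft potentials) Let $\gamma\in[-3,-2]$ and $k=-\frac12(\gamma+2)(\gamma+6)\in[0,\frac32]$. Suppose that
\begin{equation}\label{eq:sub}
P:=\int_{\{g_0>1\}}\jap{v}^kg_0^p<\infty\qquad\text{for some }p>1+\frac k3 .
\end{equation}
Then there are $C,\alpha>0$, depending only on $\gamma,\Lambda,T,p,P$, such that
\begin{equation}\label{eq:stab}
\sup_{t\in[0,T]}W_2(f_t,g_t)\le C\left(W_2^2(f_0,g_0)+H(f_0|g_0)\right)^\alpha .
\end{equation}
\item[(iii)] (Critical Coulomb case) Let $\gamma=-3$. There is $\varepsilon_*=\varepsilon_*(\Lambda)>0$ such that $f_0=g_0$ implies $f=g$ whenever
\begin{equation}\label{eq:crit}
\limsup_{m\to\infty}\ m^{1/2}\int\jap{v}^{9/2}\frac{g_0^2}{g_0+m}<\varepsilon_* .
\end{equation}
\end{enumerate}
In each case, exactly one H-solution starts from $g_0$.
\end{theorem}

\begin{remark}
Let $\gamma=-3$. Condition \eqref{eq:sub} has $k=\frac32$ and $p>\frac32$. By interpolation with the energy, it holds for every $g_0\in\PL\cap L^q$ with $q>3$. The limit in \eqref{eq:crit} is zero if $\jap{v}^3g_0\in L^{3/2}$, by dominated convergence. Condition \eqref{eq:crit} also allows singularities $\epsilon|v-v_0|^{-2}$ with $\epsilon$ small.
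\end{remark}

The second result holds with no condition on the datum.

\begin{theorem}\label{thm:reg}
Let $\gamma\in[-3,-2]$ and let $f$ be any H-solution on $[0,T]$ with $f_0\in\PL$. For every $\tau\in(0,T)$,
\[
\sup_{t\in[\tau,T]}\|f_t\|_{L^\infty(\R^3)}\le C(\gamma,\Lambda,\tau,T).
\]
On $(0,T]\times\R^3$, $f$ is a classical solution, $C^\infty$ in $v$ and $C^1$ in $t$. Two H-solutions that agree at a time $s>0$ agree on $[s,T]$.
\end{theorem}

\begin{remark}
The Hessian and moment hypotheses of \cite[Theorem 1.1]{Tabary} imply \eqref{eq:sub}; see Appendix \ref{app:compare}. So for every $\gamma\neq-2$, Theorem \ref{thm:main} contains the uniqueness statement of that theorem. At $\gamma=-2$ it does so if the Hessian bound is assumed there too. On the other hand, we estimate $W_2(f_t,g_t)$, and we do not recover Tabary's linear estimate for $H(f_t|g_t)$. Uniqueness from an arbitrary datum in $\PL$ remains open for $\gamma\le-2$.
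\end{remark}

\subsection{Review of the literature and discussion}

\noindent\textbf{Uniqueness.} Fournier and Gu\'erin \cite{FG} proved stability for $\gamma>-3$ among solutions with $|\cdot|^\gamma*f\in L^1_tL^\infty_v$. For $\gamma\in(-2,0)$ they deduced global well-posedness under a moment of order greater than $\gamma^2/(2+\gamma)$. Theorem \ref{thm:main}(i) is a short observation showing that their criterion holds for every H-solution. In the Coulomb case, uniqueness is known in $L^1_tL^\infty_v$ \cite{Fournier}, in $L^\infty_tL^p_v$ with $p>\frac32$ \cite{CG}, and under Prodi--Serrin conditions \cite{ABDL}. At the critical level, smooth solutions with weighted $L^{3/2}$ data were built in \cite{GGL}, uniqueness in $L^{3/2}$ is the subject of \cite{GuSun}, and well-posedness around a weighted $H^{-1/2}$ space is proved in \cite{HJL}. We do not cover all the data of \cite{HJL}.

As far as we know, these Coulomb results all compare two solutions that both have more regularity than the definition of H-solutions provides, and \cite{Tabary} is the only earlier result in which one solution is an H-solution subject to moment conditions alone.

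\medskip
\noindent\textbf{Regularity.} Guillen and Silvestre \cite{GS} proved that the Fisher information of smooth solutions decreases, which rules out blow-up. It follows that, from a rough datum with enough moments, \emph{some} weak solution is smooth for $t>0$ \cite{DGGL,Ji}. The partial regularity theorems of \cite{GGIV,GIJV} use De Giorgi's method with truncated entropies, as we do. They concern \emph{suitable} solutions, for which the truncated entropy inequality is part of the definition.

The closest work to Theorem \ref{thm:reg} is that of Xu \cite{Xu}, who proved the same $L^\infty$ bound for $\gamma=-3$ as an a priori estimate for smooth, rapidly decaying solutions. Our treatment of large velocities shares its mechanism with his. The weak radial diffusion is compensated by the tangential diffusion and by collisions inside the level set. In \cite{Xu} this gives a mixed Nash inequality and an exterior De Giorgi iteration with weight $\jap{v}^{3/2}$. Here it takes the form of a Faber--Krahn inequality (Lemma \ref{lem:FK}), proved by a different argument for all very soft potentials. Xu starts from a bound on a weighted Fisher information, a quantity that cannot be differentiated along an H-solution. We therefore control large velocities first and use the Fisher information last.

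\medskip
\noindent\textbf{The chain rule.} The main obstacle is to justify an entropy computation for an arbitrary H-solution. A chain rule for $H$ was proved in \cite{CDDW} for $\gamma>-3$ under additional $L^p$ bounds. Duong and He \cite{DH} observed that $L$ commutes with Gaussian convolution, and removed these bounds for kernels regularized at $z=0$. They note that their method does not apply to the power laws. We use the same commutation, together with the fact that $L(\psi+\psi')$ vanishes to \emph{second} order on the diagonal for smooth $\psi$. This absorbs the singularity (Lemma \ref{lem:mollify}).

\subsection{Definitions and notation}

\begin{defi}\label{def:H}
An H-solution on $[0,T]$ is a weakly continuous family of probability densities $(f_t)$, with constant momentum and constant finite energy, such that $H(f_t)+\int_0^tD(f_s)\,ds\le H(f_0)<\infty$ and, for all $\varphi\in C_c^2(\R^3)$ and $t\in[0,T]$,
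\[
\int\varphi f_t-\int\varphi f_0=-\int_0^t\!\iint|z|^\gamma\sqrt{f_sf_s'}\;L\sqrt{f_sf_s'}\cdot L(\varphi+\varphi')\,ds .
\]
\end{defi}

We set $N=(1+D(f))^{1/2}$. The entropy is bounded below on $\PL$, so
\begin{equation}\label{eq:apriori}
f_t\in\PL,\qquad\int_IN^2\,dt\le C\quad\text{for every interval $I\subset[0,T]$ with }|I|\le2 .
\end{equation}
Sections \ref{sec:entropy} and \ref{sec:bounds} use only \eqref{eq:apriori} and the equation, so any time may be taken there as the origin. Unless stated otherwise, $C$ and $c_0$ denote large and small positive constants that depend only on $\gamma$ and $\Lambda$ and may change between lines.

We write $\jap{v}=(1+|v|^2)^{1/2}$, $f\wedge m=\min(f,m)$ and $B_R=B(0,R)$. For $\Omega\subset\R^3$, let $\Omega^\delta=\{v:\dist(v,\R^3\setminus\Omega)>\delta\}$. Let $b=\nabla\cdot a=-2|z|^\gamma z$ and $c=-\nabla\cdot b$. Thus $c=2(\gamma+3)|z|^\gamma$ if $\gamma>-3$, and $c=8\pi\delta_0$ if $\gamma=-3$. We put $A[f]=a*f$, $b[f]=b*f$ and $c[f]=c*f$. Classical solutions satisfy
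\[
\partial_tf=A[f]:\nabla^2f+c[f]f .
\]
We also use the smooth kernel $\tilde a(z)=\jap{z}^\gamma(|z|^2\Id-z\otimes z)\le a(z)$. For a level $m\ge1$, let
\[
\beta_m(s)=s\ln_+(s/m)-(s-m)_+,\qquad\lambda_m=m^{|\gamma|/3}.
\]
The truncated entropy $\int\beta_m(f)$ is the relative entropy of $f$ with respect to $f\wedge m$, corrected for the difference of masses. The time scale attached to the level $m$ is $1/\lambda_m$.

Section \ref{sec:entropy} establishes the truncated entropy estimate. Section \ref{sec:bounds} turns it into pointwise bounds, and Section \ref{sec:unique} deduces uniqueness. The appendices contain the Faber--Krahn inequality and the comparison with \cite{Tabary}.

\section{The truncated entropy estimate}\label{sec:entropy}

\subsection{Setup}

We first collect what the energy, the entropy and its production give at a fixed time. The first two estimates below are classical, and we recall their short proofs.

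\begin{lemma}\label{lem:static}
Let $\gamma\in[-3,0)$ and $f\in\PL$. For all $v,\xi\in\R^3$,
\begin{equation}\label{eq:ell}
\xi\cdot\big(\tilde a*(f\wedge1)\big)(v)\,\xi\ge c_0\jap{v}^\gamma\left(|\xi|^2+|v\times\xi|^2\right).
\end{equation}
If $D(f)<\infty$, then
\begin{gather}
\int\jap{v}^\gamma\left(|\nabla\sqrt f|^2+|v\times\nabla\sqrt f|^2\right)+\|\jap{v}^\gamma f\|_{3}\le CN^2,\label{eq:fisher}\\
\big\||\cdot|^{-s}*f\big\|_\infty\le C_sN^s\qquad\text{for }0\le s<2,\ s\le4+\gamma,\label{eq:pot}\\
\int_{\{f>1\}}\jap{v}^{7/4}f\,(1+\ln^2f)\le CN^{1/2}.\label{eq:tail}
\end{gather}
\end{lemma}

\begin{proof}
For some $R=R(\Lambda)$, the function $\rho=(f\wedge1)\one_{B_R}$ has mass at least $c_0$. Let $\bar v$ be its barycenter. Since $\rho\le\one_{B_R}$ cannot concentrate near a line,
\[
\int|z\times\xi|^2\rho'\,dv'=|(v-\bar v)\times\xi|^2\int\rho+\int|(v'-\bar v)\times\xi|^2\rho'\,dv'\ge c_0\left(|(v-\bar v)\times\xi|^2+|\xi|^2\right).
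\]
As $|\bar v|\le R$, and $\jap{z}^\gamma\ge c_0\jap{v}^\gamma$ for $v'\in B_R$, this gives \eqref{eq:ell}.

By Desvillettes' theorem \cite{Desv}, $D(f)<\infty$ implies $\sqrt f\in H^1_{loc}$. Let $\zeta\in C_c^\infty$ with $0\le\zeta\le1$ and $|\nabla\zeta|\le1$. Replace $a$ by $\zeta\zeta'\tilde a$ in $D(f)$, expand the square and integrate the cross term by parts:
\[
D(f)\ge4\int\zeta\,\nabla\sqrt f\cdot\big(\tilde a*(\zeta f)\big)\nabla\sqrt f-\iint\partial_i\partial_j'(\zeta\zeta'\tilde a_{ij})ff'.
\]
The last integral is at most $C\iint\jap{z}^2ff'\le C$. Let $\zeta\uparrow1$. Then \eqref{eq:ell} and Sobolev's inequality give \eqref{eq:fisher}.

For \eqref{eq:pot}, fix $x\in\R^3$ and $\varrho\in(0,1]$. We claim that
\[
\int_{B(x,1)}|v-x|^{-s}f\le C_s\left(\varrho^{2-s}\jap{x}^{-\gamma-2}N^2+\varrho^{-s}\jap{x}^{-2}\right).
\]
In dimensions two and three, Sobolev's embedding and scaling give
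\[
\int_{|y|<\varrho}|y|^{-s}\varphi^2\le C_s\int_{|y|<\varrho}\left(\varrho^{2-s}|\nabla\varphi|^2+\varrho^{-s}\varphi^2\right),
\]
while $|y|^{-s}\le\varrho^{-s}$ elsewhere. If $|x|\le4$, apply this to $\sqrt f$ in dimension three. If $|x|>4$, apply it on each sphere $\{|v|=r\}$ meeting $B(x,1)$, around the point $x_r=rx/|x|$, and note that $|v-x_r|\le2|v-x|$ on that sphere. Only the tangential gradient appears, whose length is $|v\times\nabla\sqrt f|/|v|$. The claim then follows from \eqref{eq:fisher} and the energy bound. The choice $\varrho=(N\jap{x})^{-1}$ yields \eqref{eq:pot}.

Finally, H\"older's inequality gives
\[
\int\jap{v}^{7/4}f^{23/22}\le\Big(\int\jap{v}^{-9}f^3\Big)^{1/44}\Big(\int\jap{v}^2f\Big)^{43/44}\le CN^{3/22},
\]
which implies \eqref{eq:tail}.
\end{proof}

Until the end of Section \ref{sec:bounds}, $\gamma\in[-3,-2]$ and $f$ is an H-solution with $f_0\in\PL$. When $D(f_t)<\infty$, \eqref{eq:fisher} and the energy bound give $\nabla f\in L^{3/2}_{loc}$ and $\jap{v}^{\gamma+2}\nabla f\in L^1$. The equation reads $\partial_tf=\nabla\cdot J$, with
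\[
J=\int a(z)(f'\nabla f-f\nabla'f')\,dv'=A[f]\nabla f-b[f]f .
\]
By Cauchy--Schwarz and \eqref{eq:pot},
\begin{equation}\label{eq:flux}
\|J\|_1^2\le\int\frac{|J|^2}f\le2\big\||\cdot|^{\gamma+2}*f\big\|_\infty D(f)\le CN^3 .
\end{equation}
Thus $J\in L^1([0,T]\times\R^3)$. Viewing the equation as a continuity equation with velocity $-J/f$ \cite[Theorem 8.3.1]{AGS}, we also get
\begin{equation}\label{eq:holder}
W_2(f_s,f_t)\le C\int_s^tN^{3/2}\le C(t-s)^{1/4}\qquad\text{for }0\le t-s\le1 .
\end{equation}

\subsection{Using $\ln_+(f/m)$ as a test function}

Let $G_\varepsilon$ be the centered Gaussian of covariance $\varepsilon^2\Id$ on $\R^3$, and $f^\varepsilon=G_\varepsilon*f$. For $\varepsilon\ge0$, set
\[
\mathcal E_\varepsilon(g,\varphi)=\iint(|z|+\varepsilon)^\gamma\,|z\times(\nabla\varphi-\nabla'\varphi')|^2\,gg'.
\]
The next lemma is the key point. Moving the mollifier from the test function to the density also removes the singularity of the kernel.

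\begin{lemma}\label{lem:mollify}
For every $\varepsilon>0$ and every Lipschitz function $\varphi$,
\[
\mathcal E_0(f,G_\varepsilon*\varphi)\le C\,\mathcal E_\varepsilon(f^\varepsilon,\varphi),\qquad\mathcal E_\varepsilon(f^\varepsilon,\ln f^\varepsilon)\le C\,D(f),
\]
with an absolute constant $C$.
\end{lemma}

\begin{proof}
By dilation we may take $\varepsilon=1$. Write $x=(v,v')$, $F=ff'$, $\mathbf G=G_1\otimes G_1$ and $W(x)=(1+|z|)^\gamma$. We have $W(x)\le C\jap{x-y}^3W(y)$. Each component of $L$ is a skew-symmetric linear vector field on $\R^6$, so it commutes with convolution by the radial function $\mathbf G$.

Let $\psi=G_1*\varphi$ and $U=L(\varphi+\varphi')$. Then
\[
\Xi:=z\times(\nabla\psi-\nabla'\psi')=\mathbf G*U .
\]
For $j\le2$ and $|\tilde x-x|\le1$, the integral $\int|\nabla^j\mathbf G(\tilde x-y)|^2\,\mathbf G(x-y)^{-1}\jap{x-y}^3\,dy$ is bounded by an absolute constant. Hence, by Cauchy--Schwarz,
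\[
W(x)|\nabla^j\Xi(\tilde x)|^2\le CW(x)\int\frac{\mathbf G(x-y)}{\jap{x-y}^{3}}|U(y)|^2dy\le C\,\mathbf G*(W|U|^2)(x).
\]
If $|z|\ge1$, use this with $j=0$ and $\tilde x=x$. If $|z|<1$, observe that $\Xi$ and $\nabla\Xi$ both vanish on $\{v=v'\}$. Taylor's formula gives $|\Xi(x)|\le C|z|^2\sup_{|\tilde x-x|\le1}|\nabla^2\Xi(\tilde x)|$, and $|z|^{\gamma+4}\le1\le CW(x)$. In both cases
\[
|z|^\gamma|\Xi|^2\le C\,\mathbf G*(W|U|^2).
\]
Integrating against $F$ proves the first inequality, because $\mathbf G*F=f^1\otimes f^1$.

For the second, commutation and Cauchy--Schwarz give
\[
\frac{|L(\mathbf G*F)|^2}{\mathbf G*F}\le\mathbf G*\frac{|LF|^2}F .
\]
Integrate against $W$ and use $\mathbf G*W\le CW\le C|z|^\gamma$.
\end{proof}

\begin{prop}[Chain rule]\label{prop:chain}
Let $m\ge1$ and $0\le\omega\in C_c^\infty(\R^3)$. For all $0\le s\le t\le T$,
\[
\int\omega\beta_m(f_t)-\int\omega\beta_m(f_s)=-\int_s^t\Big(\int J\cdot\nabla\big(\omega\ln_+(f/m)\big)\,dv\Big)d\tau .
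\]
\end{prop}

\begin{proof}
Here constants may depend on $m$ and $\omega$. For $\varepsilon\le1$ let $\varphi_\varepsilon=\omega\ln_+(f^\varepsilon/m)$ and $\psi_\varepsilon=G_\varepsilon*\varphi_\varepsilon$. Since $J\in L^1$, the function $f^\varepsilon$ is absolutely continuous in time, and
\begin{equation}\label{eq:chaineps}
\frac d{dt}\int\omega\beta_m(f^\varepsilon)=-\int J\cdot\nabla\psi_\varepsilon=-\iint|z|^\gamma L\sqrt{ff'}\cdot\sqrt{ff'}\,L(\psi_\varepsilon+\psi_\varepsilon').
\end{equation}

\textit{Step 1.} We show that $\mathcal E_\varepsilon(f^\varepsilon,\varphi_\varepsilon)\le CN^2$. Write $g=f^\varepsilon$, $q=\nabla\ln g$ and $\vartheta=\omega\one_{\{g>m\}}$, so that $\nabla\varphi_\varepsilon=\vartheta q+\ln_+(g/m)\nabla\omega$. By Jensen's inequality, \eqref{eq:fisher} and \eqref{eq:pot},
\[
\int_{\supp\omega}g|q|^2+\|g\|_{L^3(\supp\omega)}\le CN^2,\qquad\big\||\cdot|^{\gamma+2}*g\big\|_\infty\le CN .
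\]
The term $\ln_+(g/m)\nabla\omega$ therefore contributes at most
\[
CN\int_{\supp\omega}g^{4/3}\le CN\|g\|_{L^3(\supp\omega)}^{1/2}\le CN^2 .
\]
For the term $\vartheta q$, by symmetry it suffices to integrate over $\{\vartheta\ge\vartheta'\}$. There we write
\[
\vartheta q-\vartheta'q'=\vartheta'(q-q')+(\vartheta-\vartheta')q .
\]
The first part contributes at most $C\mathcal E_\varepsilon(g,\ln g)\le CN^2$, by Lemma \ref{lem:mollify}. If $\vartheta>\vartheta'$, then $v\in\supp\omega$, and either $g'\le m$ or $\vartheta-\vartheta'=\omega-\omega'$. Both $|\cdot|^{\gamma+2}*(g\wedge m)$ and $|z|^{\gamma+2}(\omega-\omega')^2$ are bounded. So the second part contributes at most $C\int_{\supp\omega}g|q|^2\le CN^2$.

\textit{Step 2.} By Step 1 and Lemma \ref{lem:mollify}, the function $|z|^{\gamma/2}\sqrt{ff'}L(\psi_\varepsilon+\psi'_\varepsilon)$ has norm at most $CN$ in $L^2(\R^6)$. Fix a time with $N<\infty$. As $\varepsilon\to0$, $f^\varepsilon\to f$ in $W^{1,1}_{loc}$. Since $\nabla f=0$ a.e.\ on $\{f=m\}$, both $\varphi_\varepsilon$ and $\psi_\varepsilon$ converge in $W^{1,1}$ to $\varphi=\omega\ln_+(f/m)$. The function above thus converges locally in measure, hence weakly in $L^2$, to $|z|^{\gamma/2}\sqrt{ff'}L(\varphi+\varphi')$.

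It follows that the right side of \eqref{eq:chaineps} tends to $-\int J\cdot\nabla\varphi$. (The symmetrization can be undone because $\iint|z|^{\gamma+2}ff'|\nabla\varphi|^2<\infty$.) It is also dominated by $CN^2$, which is integrable in time. Finally, $\int\omega\beta_m(f_t^\varepsilon)\to\int\omega\beta_m(f_t)$ for every $t$, by Fatou's lemma and Jensen's inequality.
\end{proof}

\subsection{Evolution of the truncated entropy}

With $k$ as in Theorem \ref{thm:main}, define
\[
Y_m(\Omega)=\int_{\Omega\cap\{f>m\}}\jap{v}^kf\,\big(1+\ln^2(f/m)\big).
\]
Since $k\le\frac32$, \eqref{eq:tail} gives, for all $m\ge1$ and $R\ge0$,
\begin{equation}\label{eq:Ytail}
Y_m(\{|v|\ge R\})\le C\jap{R}^{-1/4}N^{1/2}.
\end{equation}

\begin{prop}\label{prop:evol}
Let $m,K\ge1$, and let $\xi:\R^3\to[0,1]$ be smooth with $|\nabla\xi|\le K$. Put $\chi=\jap{v}^{k/2}\xi$. For all $0\le s\le t\le T$,
\[
\int\chi^2\beta_m(f_t)+\int_s^t\mathcal G\le\int\chi^2\beta_m(f_s)+\int_s^t\mathcal B ,
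\]
where the good and bad terms are
\[
\mathcal G=\int_{\{f>m\}}\chi^2\,\nabla\sqrt f\cdot A[f\wedge m]\nabla\sqrt f,\qquad\mathcal B=CK^2(\lambda_m+N)\,Y_m(\{\xi>0\}).
\]
\end{prop}

\begin{proof}
By monotone convergence we may assume that $\xi$ has compact support. Fix a time with $N<\infty$, and set
\[
\bar f=f\wedge m,\qquad e=(f-m)_+,\qquad\ell=\ln_+(f/m),\qquad q=\nabla\ell .
\]
Then $fq=\nabla e$, $\bar fq=m\nabla\ell$ and $\nabla f=fq+\nabla\bar f$. By Proposition \ref{prop:chain}, it suffices to show that
\[
\mathcal T:=\int J\cdot\nabla(\chi^2\ell)\ge\mathcal G-\mathcal B .
\]
In each double integral below, one variable stays in a compact set. The integrals converge absolutely, and the integrations by parts are justified, by the integrability of $\nabla f$ noted before \eqref{eq:flux}.

Let $\sigma=CK\jap{v}^{k/2}\one_{\{\xi>0\}}$ and $\mathcal Y=\int_{\{f>m\}}\sigma^2f(1+\ell^2)$. For $C$ large,
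\[
\chi+|\nabla\chi|\le\sigma,\qquad|\chi-\chi'|\le|z|(\sigma+\sigma').
\]
We must bound all errors by $C(\lambda_m+N)\mathcal Y$. The function $\bar f+m\ell$ is at most $f$, and at most $C_rm^{1-1/r}f^{1/r}$ for every $r\ge1$. Splitting a convolution at $|z|=m^{-1/3}$ and using H\"older's inequality, we get
\begin{equation}\label{eq:low}
|\cdot|^{-n}*(\bar f+m\ell)\le C_n\,m^{n/3}\qquad\text{for real }n\in[0,3).
\end{equation}
In particular $|A[\bar f]|+|b[\bar f]|+c[\bar f]\le C\lambda_m$, including when $\gamma=-3$.

\textit{Step 1: decomposition.} If $f(v)>m$, then $f'\nabla f-f\nabla'f'=ff'(q-q')-f\nabla'\bar f'$. Let $X=\chi q-\chi'q'$, so that $\chi(q-q')=X+(\chi'-\chi)q'$. After symmetrization, $\mathcal T=\mathcal T_0+\dots+\mathcal T_4$, where
\begin{gather*}
\mathcal T_0=\frac12\iint ff'\,X\cdot aX,\qquad\mathcal T_1=2\iint ff'\ell\,\nabla\chi\cdot aX,\\
\mathcal T_2=-\frac12\iint(\chi-\chi')^2\,\nabla e\cdot a\nabla'e',\qquad\mathcal T_3=2\iint(\chi'-\chi)f\ell\,\nabla\chi\cdot a\nabla'e',\\
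\mathcal T_4=-\int f\,b[\bar f]\cdot\nabla(\chi^2\ell)=-\int\chi^2e\,c[\bar f]-2\int\chi\beta_m(f)\,b[\bar f]\cdot\nabla\chi .
\end{gather*}

\textit{Step 2: errors.} By \eqref{eq:low}, $|\mathcal T_4|\le C\lambda_m\mathcal Y$. By Young's inequality and \eqref{eq:pot}, $|\mathcal T_1|\le\frac12\mathcal T_0+CN\mathcal Y$. In $\mathcal T_2$ and $\mathcal T_3$ we integrate by parts to remove the derivatives from $e$ and $e'$. Each derivative falling on $a$ is compensated by a factor $\chi-\chi'$, so no Dirac mass appears, and
\[
|\mathcal T_2|+|\mathcal T_3|\le C\iint|z|^{\gamma+2}\left[(\sigma+\sigma')^2ee'+\sigma(\sigma+\sigma')f\ell e'\right]\le CN\mathcal Y .
\]
The last step uses $\sigma\sigma'\ell\le\sigma^2\ell^2+\sigma'^2$ and \eqref{eq:pot}.

\textit{Step 3: coercivity.} Replace $f'$ by $\bar f'\le f'$ in $\mathcal T_0$, expand the square, and drop the non-negative term quadratic in $q'$. This gives
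\[
\mathcal T_0\ge2\mathcal G-\iint\chi\chi'\,\nabla e\cdot a\nabla'(m\ell').
\]
After integration by parts in both variables, the last integral is bounded by
\[
C\int\sigma e\;\big(c+|\cdot|^{\gamma+1}+|\cdot|^{\gamma+2}\big)*(\sigma m\ell).
\]
On $\{|z|\le1\}$ we have $\sigma\sigma'\le C\sigma^2$, so by \eqref{eq:low} this region contributes at most $C\lambda_m\mathcal Y$. When $\gamma=-3$, the Dirac mass gives $Cm\int\sigma^2e\ell$, which obeys the same bound. On $\{|z|>1\}$ the kernel is bounded and $m\ell\le e$, so the contribution is at most $C(\int\sigma e)^2\le C\mathcal Y$. Altogether,
\[
\mathcal T\ge\tfrac12\mathcal T_0-C(\lambda_m+N)\mathcal Y\ge\mathcal G-C(\lambda_m+N)\mathcal Y .\qedhere
\]
\end{proof}

\subsection{Control of the bad term at a higher level}

The matrix $A[f\wedge m]$ includes the diffusion created by the level set $\{f\ge m\}$ itself. The next inequality, proved in Appendix \ref{app:FK}, takes advantage of this.

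\begin{lemma}[Faber--Krahn inequality]\label{lem:FK}
There is $\theta_0=\theta_0(\gamma,\Lambda)>0$ with the following property. Let $f\in\PL$, $m\ge1$ and $0<\theta\le\theta_0$. Let $E\subset\{f\ge m\}$ satisfy $m^{1+k/3}\int_E\jap{v}^k\le\theta^3$. Then every $\varphi\in H^1_{loc}$ that vanishes a.e.\ outside $E$ satisfies
\[
\lambda_m\int\varphi^2\le C\theta\int\nabla\varphi\cdot A[f\wedge m]\nabla\varphi .
\]
\end{lemma}

We now introduce the normalized quantities
\[
\mathcal H_m(f_s,\Omega)=m^{k/3}\int_\Omega\jap{v}^k\beta_m(f_s),\qquad Z(m,\Omega,I)=m^{k/3}\lambda_m^{1/2}\,\|Y_m(\Omega)\|_{L^2(I)} .
\]

\begin{lemma}\label{lem:step}
Let $m\ge1$, $\delta\in(0,1]$, and let $\Omega$ be open. Let $I=[s,t]\subset[0,T]$ with $|I|\le2/\lambda_m$, and put $u=\mathcal H_m(f_s,\Omega)+Z(m,\Omega,I)$. If $u\le c_0\delta^6$, then
\[
Z\big((1+\delta)m,\Omega^\delta,I\big)\le C\delta^{-7}u^{7/6}.
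\]
\end{lemma}

\begin{proof}
Choose cutoffs $\xi,\tilde\xi$ with gradients at most $C/\delta$, such that $\{\xi>0\}\subset\Omega$, $\xi=1$ on $\supp\tilde\xi$, and $\tilde\xi=1$ on $\Omega^\delta$. Let $\chi=\jap{v}^{k/2}\xi$, $\tilde\chi=\jap{v}^{k/2}\tilde\xi$ and $U=m^{-k/3}u$. By \eqref{eq:apriori}, $\|\lambda_m+N\|_{L^2(I)}\le C\lambda_m^{1/2}$. Proposition \ref{prop:evol} therefore gives
\[
\sup_I\int\chi^2\beta_m(f)+\int_I\mathcal G\le C\delta^{-2}U .
\]
For $j\ge0$ let $m_j=2^j(1+\delta/2)m$. Since $\beta_m(y)\ge c_0\delta^2y$ for $y\ge m_0$,
\begin{equation}\label{eq:mass}
\sup_I\int_{\{f>m_0\}}\chi^2f\le C\delta^{-4}U .
\end{equation}
Set $\varphi_j=\tilde\chi(\sqrt f-\sqrt{m_j})_+$. From the last two estimates and $|A[f\wedge m]|\le C\lambda_m$,
\[
\int_I\int\nabla\varphi_j\cdot A[f\wedge m]\nabla\varphi_j\le2\int_I\mathcal G+C\lambda_m|I|\,\delta^{-2}\delta^{-4}U\le C\delta^{-6}U .
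\]
The function $\varphi_j$ vanishes outside $E_j=\{f>m_j,\ \xi=1\}$. By \eqref{eq:mass}, Lemma \ref{lem:FK} applies to $E_j$ with $\theta^3=C2^{-j}\delta^{-6}u$. Hence
\[
\lambda_m\int_I\int\varphi_j^2\le C2^{-j/3}\delta^{-8}u^{1/3}U .
\]
Let $\hat m=(1+\delta)m$. On $\Omega^\delta\cap\{2^j\hat m<f\le2^{j+1}\hat m\}$ we have $\jap{v}^kf\le C\delta^{-2}\varphi_j^2$ and $\ln(f/\hat m)\le j+1$. Summing over $j$,
\[
\lambda_m\int_I\int_{\Omega^\delta\cap\{f>\hat m\}}\jap{v}^kf\,\big(1+\ln^2(f/\hat m)\big)^2\le C\delta^{-10}u^{1/3}U .
\]
By Cauchy--Schwarz in $v$ and \eqref{eq:mass}, $\lambda_m\int_IY_{\hat m}(\Omega^\delta)^2\le C\delta^{-14}u^{1/3}U^2$. This is the claim.
\end{proof}

\section{Pointwise bounds}\label{sec:bounds}

We iterate Lemma \ref{lem:step} to bound $f$ at large velocities and for short times. A localized Fisher information then extends the bound to all positive times.

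\subsection{Large velocities and short times}

\begin{prop}\label{prop:eps}
There is $c_*=c_*(\gamma,\Lambda)>0$ with the following property. Let $m\ge1$, $\kappa\in(0,1]$, $I=[t-\kappa/\lambda_m,t]\subset[0,T]$, and let $\Omega$ be open. If $Z(m,\Omega,I)\le c_*\kappa^4$, then $f_t\le2m$ a.e.\ on $\Omega^1$.
\end{prop}

\begin{proof}
Let $\delta_n=2^{-n-2}$. Starting from $m_0=m$ and $\Omega_0=\Omega$, set $m_{n+1}=(1+\delta_n)m_n$ and $\Omega_{n+1}=\Omega_n^{\delta_n}$. Then $m_n\le2m$ and $\Omega_n\supset\Omega^1$. Let $s_0=\min I$ and $Z_n=Z(m_n,\Omega_n,[s_n,t])$. Given $s_n$, Chebyshev's inequality provides $s_{n+1}\in[s_n,s_n+\delta_n|I|]$ with
\[
\mathcal H_{m_n}(f_{s_{n+1}},\Omega_n)\le m_n^{k/3}\,Y_{m_n}(\Omega_n)(s_{n+1})\le(\delta_n\kappa)^{-1/2}Z_n .
\]
Lemma \ref{lem:step} on $[s_{n+1},t]$ gives
\[
Z_{n+1}\le C2^{8n}\kappa^{-7/12}Z_n^{7/6},\qquad\text{provided }2(\delta_n\kappa)^{-1/2}Z_n\le c_0\delta_n^6 .
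\]
For $c_*$ small, induction shows that the proviso always holds and that $Z_n\le c_*\kappa^42^{-48n}$. Thus $f\le2m$ a.e.\ on $[t-|I|/2,t]\times\Omega^1$. Weak continuity gives the bound at time $t$.
\end{proof}

Let $\tau\in(0,1]$. Take $m=1$, $\kappa=\tau$ and $\Omega=\{|v|>R-1\}$. By \eqref{eq:Ytail}, $Z\le CR^{-1/4}$. So there is $R=R(\gamma,\Lambda,\tau)\ge1$ such that
\begin{equation}\label{eq:ext}
f\le2\qquad\text{on }[\tau,T]\times\{|v|>R\}.
\end{equation}

\begin{prop}\label{prop:short}
There are $\varepsilon_1,C_1>0$, depending on $\gamma$ and $\Lambda$, with the following property. Let $\varepsilon\in[0,\varepsilon_1]$, $\nu\in(0,\frac12]$, $K\ge1$ and $M\in[1,\infty]$, and suppose that
\[
\mathcal H_m(f_0,B_{m^8+1})\le\varepsilon+Km^{-\nu}\qquad\text{for }1\le m\le M .
\]
Then there are $t_0,C_2>0$, depending only on $\gamma,\Lambda,K,\nu$, such that
\[
\|f_t\|_\infty^{|\gamma|/3}\le\mu(t):=C_1\varepsilon^{1/4}t^{-1}+C_2t^{-4/(4+\nu)}
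\]
for every $t\in(0,\min(t_0,T)]$ with $\mu(t)\le\lambda_M$.
\end{prop}

\begin{proof}
Let $h_j=\mathcal H_{2^j}(f_0,B_{2^{8j}+1})$ and $z_j=Z(2^j,\R^3,[0,\min(t_0,T,1/\lambda_{2^j})])$. To estimate $z_{j+1}$, use Lemma \ref{lem:step} with $\delta=1$ inside $B_{2^{8j}}$. Outside, use \eqref{eq:Ytail} and $m^{k/3}\lambda_m^{1/2}\le m$. For $\varepsilon_1$ small, this yields
\[
z_{j+1}\le\tfrac12(h_j+z_j)+C2^{-j}\qquad\text{whenever }h_j+z_j\le4\varepsilon_1 .
\]
Fix $j_0$ with $(K+2C)2^{-\nu j_0}\le\varepsilon_1$. By \eqref{eq:Ytail} and \eqref{eq:apriori}, $z_{j_0}\le C2^{j_0}t_0^{1/4}$, which is at most $2\varepsilon_1$ for $t_0$ small. By induction, for $j\ge j_0$ with $2^j\le M$,
\[
z_j\le2\varepsilon_1\qquad\text{and}\qquad z_j\le\varepsilon+K'2^{-\nu j},\qquad K'=K'(\gamma,\Lambda,K,\nu).
\]
Given $t$, let $j$ be the least integer with $\lambda_{2^j}\ge\mu(t)/4$, and put $\kappa=t\lambda_{2^j}$. Then $\lambda_{2^{j+1}}\le\mu(t)\le\lambda_M$, and
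\[
\kappa^4\ge(C_1/4)^4\varepsilon,\qquad\kappa^42^{\nu j}\ge t^4\lambda_{2^j}^{4+\nu}\ge(C_2/4)^{4+\nu}.
\]
Choose $C_1$ and $C_2$ so that these imply $c_*\kappa^4\ge\varepsilon+K'2^{-\nu j}$. The constant $C_1$ depends only on $c_*$, so we may assume $C_1\varepsilon_1^{1/4}\le\frac12$. Decreasing $t_0$, we then have $\kappa\le1$ and $j\ge j_0$. Proposition \ref{prop:eps} on $[0,t]$ gives $\|f_t\|_\infty\le2^{j+1}$.
\end{proof}

\subsection{Propagation of boundedness}

We need two further ingredients. The first is the usual parabolic bootstrap.

\begin{lemma}\label{lem:smooth}
Suppose that $f\le M$ on $(s,t]\times\Omega$, with $\Omega$ open. Then $f$ is a classical solution there, $C^\infty$ in $v$, and all its velocity derivatives are $C^1$ in time. On each compact subset, these derivatives are bounded in terms of $\gamma,\Lambda,M$ and the two sets.
\end{lemma}

\begin{proof}
Locally, $A[f]$ and $b[f]$ are bounded, $A[f]$ is uniformly elliptic, and $\nabla f=2\sqrt f\,\nabla\sqrt f\in L^2_{t,v}$. The De Giorgi--Nash theorem shows that $f$ is locally H\"older continuous in $(t,v)$.

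Let $\zeta\in C_c^\infty(\Omega)$. In the interior of $\{\zeta=1\}$, the coefficients generated by $(1-\zeta)f$ are smooth in $v$. By \eqref{eq:holder}, they and their velocity derivatives are H\"older continuous in time. Consequently, if the velocity derivatives of $f$ up to order $n$ are locally H\"older continuous, so are those of $A[f]$, $\nabla A[f]$ and $c[f]$. Interior Schauder theory \cite[Chapters III and IV]{LSU} then gives two more velocity derivatives and one time derivative. We conclude by induction on $n$.
\end{proof}

The second is the functional inequality through which Guillen and Silvestre prove \cite[Theorem 1.1]{GS}. The Fisher information $\mathcal I(u)=\int|\nabla u|^2/u$ has first variation $\Psi_u=-2\Delta\ln u-|\nabla\ln u|^2$.

\begin{theorem}[\cite{GS}]\label{thm:GS}
Let $Q_\alpha$ be the right side of \eqref{eq:landau} with $|z|^\gamma$ replaced by $\alpha(|z|)>0$, where $r|\alpha'(r)|\le\sqrt{19}\,\alpha(r)$. Then $\int\Psi_u\,Q_\alpha(u)\le0$ for every smooth positive $u$ equal to a Gaussian outside a compact set.
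\end{theorem}

We use it for the kernel $a_1=a-\frac14\tilde a$. In this case $\alpha(r)=r^\gamma-\frac14\jap{r}^\gamma$, and $r|\alpha'|\le3r^\gamma\le4\alpha$.

\begin{proof}[Proof of the regularity statements of Theorem \ref{thm:reg}]
By Lemma \ref{lem:smooth}, it suffices to bound $f$ on $[3\tau,T]$ for small $\tau$. Let $R$ be as in \eqref{eq:ext}. In this proof, constants may also depend on $\tau$ and $T$.

\textit{Step 1: reduction to an $L^3$ bound.} Suppose that $s\ge\tau$ and $\|f_s\|_{L^3(B_R)}\le K$. By \eqref{eq:ext} and $\beta_m(y)\le m^{-2}y^3$, Proposition \ref{prop:short} applies from time $s$, with $\varepsilon=0$, $\nu=\frac12$ and $M=\infty$. So there are $t_K,C_K>0$ such that
\begin{equation}\label{eq:restart}
\|f_t\|_\infty^{|\gamma|/3}\le\frac{C_K}{t-s}\qquad\text{for }s<t\le\min(s+t_K,T).
\end{equation}
Choose $s\in[\tau,2\tau]$ with $N(s)\le C$. By \eqref{eq:fisher} and \eqref{eq:restart}, $f\le C$ on $[s+t_1/4,s+t_1]$ for some $t_1\in[c_0,\tau]$. Choose $s_1\in[s+t_1/2,s+3t_1/4]$ with $N(s_1)\le C$. Let $t^*$ be the supremum of the times $t\le T$ such that $f$ is bounded on $[s_1,t]\times\R^3$. We claim that
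\begin{equation}\label{eq:L3}
\|f_t\|_{L^3(B_R)}\le C\qquad\text{for }s_1\le t<t^* .
\end{equation}
Granting this, \eqref{eq:restart} applies with uniform constants from every time in $[s_1,t^*)$. Hence $t^*=T$ and $f\le C$ on $[s+t_1,T]$, as required.

\textit{Step 2: localization.} By Lemma \ref{lem:smooth}, $f$ is classical on $[s_1,t^*)\times\R^3$. By the same lemma and \eqref{eq:ext}, its derivatives are bounded uniformly on $[s_1,T]\times\{2R\le|v|\le6R\}$. Take cutoffs $\zeta\in C_c^\infty(B_{6R})$ and $\eta\in C_c^\infty(B_{4R})$, with $\zeta=1$ on $B_{5R}$ and $\eta=1$ on $B_{3R}$. Set
\[
\mathcal M=\epsilon e^{-|v|^2},\qquad u=\zeta f+\mathcal M,\qquad S=\partial_tu-Q_\alpha(u),\qquad\mathcal I=\mathcal I(u),
\]
with $\epsilon>0$ fixed below. By \eqref{eq:fisher}, $\mathcal I\le CN^2$. By Theorem \ref{thm:GS}, $\frac d{dt}\mathcal I\le\int\Psi_uS$. On $\{|v|\ge3R\}$ we have $|\Psi_u|\le C\jap{v}^2$ and $|S|\le C\jap{v}^2e^{-|v|^2}$. Therefore $\int(1-\eta^4)\Psi_uS\le C$.

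On $B_{4R}$ we have $f=u-\mathcal M$, and so
\begin{gather*}
S=\mathsf B:\nabla^2u-(\partial_{ij}\mathsf B_{ij})u-A[f]:\nabla^2\mathcal M-c[f]\mathcal M,\\
\mathsf B=\tfrac14\tilde a*f+a_1*\big((1-\zeta)f-\mathcal M\big).
\end{gather*}
The matrix $\mathsf B$ is bounded in $C^2(B_{4R})$. By \eqref{eq:ell}, we can fix $\epsilon=\epsilon(\gamma,\Lambda,R)$ so that $\mathsf B\ge c_0\Id$ on $B_{4R}$. Thus
\[
\eta^4S=\nabla\cdot(\eta^4\mathsf B\nabla u)+\eta^2r,\qquad|r|\le C\big(|\nabla u|+u+|A[f]|+c[f]\big)\one_{B_{4R}} .
\]
On $B_{4R}$ we have $u\ge c_0$, and the $L^2$ norms of $A[f]$ and $c[f]$ are at most $C(1+\|u\|_2)$. Moreover $\|u\|_2^2\le C\|u\|_3^{3/2}\le C\mathcal I^{3/2}$. Hence $\int r^2/u\le C(1+\mathcal I)^{3/2}$.

\textit{Step 3: the differential inequality.} Let $l=\ln u$ and $\mathcal K=\int\eta^4u|\nabla^2l|^2$. Since $u\,\partial_i\Psi_u=-2\partial_n(u\,\partial_{in}l)$, two integrations by parts give
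\[
\int\Psi_u\nabla\cdot(\eta^4\mathsf B\nabla u)=-2\int u\,\partial_{in}l\;\partial_n\big(\eta^4\mathsf B_{ij}\partial_jl\big)\le-c_0\mathcal K+C\mathcal I .
\]
Next, the identity $\int\eta^4u|\nabla l|^4=-\int u\,\nabla\cdot(\eta^4|\nabla l|^2\nabla l)$ and Young's inequality give $\int\eta^4u|\nabla l|^4\le C(\mathcal K+\mathcal I)$. So $\int\eta^4u\Psi_u^2\le C(\mathcal K+\mathcal I)$, and
\[
\int\eta^2\Psi_ur\le C(\mathcal K+\mathcal I)^{1/2}(1+\mathcal I)^{3/4}.
\]
Absorbing $\mathcal K$, we find $\frac d{dt}\mathcal I\le C(1+\mathcal I)^{3/2}$. That is,
\[
\frac d{dt}(1+\mathcal I)^{1/2}\le C(1+\mathcal I)\le CN^2 .
\]
Since $\mathcal I(s_1)\le C$, \eqref{eq:apriori} gives $\mathcal I\le C$ on $[s_1,t^*)$. Sobolev's inequality yields \eqref{eq:L3}.
\end{proof}

\section{Uniqueness and stability}\label{sec:unique}

\subsection{Subcritical data}

We recall the following estimates.

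\begin{theorem}[\cite{FG,Fournier}]\label{thm:F}
Let $f,g$ be weak solutions on $[s,T]$ with bounded energy.
\begin{itemize}
\item Let $\gamma\in(-3,0)$, and assume that $\Gamma=\||\cdot|^\gamma*f\|_\infty+\||\cdot|^\gamma*g\|_\infty\in L^1(s,T)$. Then $W_2^2(f_t,g_t)\le W_2^2(f_s,g_s)\exp(C\int_s^t\Gamma)$.
\item Let $\gamma=-3$, and assume that $\Gamma=1+\|f+g\|_\infty\in L^1(s,T)$. Then $W_2^2(f_t,g_t)\le\varrho(t)$ for a bounded function $\varrho$ satisfying
\[
\varrho(t)\le W_2^2(f_s,g_s)+C\int_s^t\Gamma\,\varrho\,\big(1+\ln_+(1/\varrho)\big).
\]
\end{itemize}
\end{theorem}

Here a weak solution is one for which $\frac d{dt}\int\varphi f=\int f(A[f]:\nabla^2\varphi+2b[f]\cdot\nabla\varphi)$ for all $\varphi\in C_b^2$. An H-solution with $\Gamma\in L^1$ has this property, by integration by parts and truncation of $\varphi$. In the Coulomb case, Osgood's lemma turns the estimate into $W_2(f_t,g_t)\le CW_2(f_s,g_s)^{\alpha}$, with $C,\alpha>0$ depending on $\Lambda$ and $\int\Gamma$. For $\gamma>-3$ we also have $\||\cdot|^\gamma*f\|_\infty\le C\|f\|_\infty^{|\gamma|/3}$. The last statement of Theorem \ref{thm:reg} therefore follows from its $L^\infty$ bound.

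\begin{proof}[Proof of Theorem \ref{thm:main}(i)]
For $\gamma\in(-2,0)$, \eqref{eq:pot} applies with $s=|\gamma|$. By \eqref{eq:apriori}, $\int_0^T\Gamma\le C(1+T)$, and Theorem \ref{thm:F} concludes.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(ii)]
Constants may now depend on $T,p,P$. Decreasing $p$, we may assume that $\nu=p-1-k/3\le\frac12$. Let $\delta=W_2^2(f_0,g_0)+H(f_0|g_0)$. Since $W_2$ is bounded on $\PL$, we may assume that $\delta$ is small.

Let $\mathfrak h=f_0\ln(f_0/g_0)-f_0+g_0\ge0$, so that $\int\mathfrak h\le\delta$. Where $g_0\le m$, we have $\beta_m(f_0)\le\mathfrak h$. Where $g_0>m$, we have $\beta_m(f_0)\le\mathfrak h+f_0\ln(g_0/m)$, and we apply Young's inequality $f_0y\le\mathfrak h+g_0(e^y-1)$ with $y=(p-1)\ln(g_0/m)$. Therefore
\[
\beta_m(f_0)\le C\big(\mathfrak h+m^{1-p}g_0^p\one_{\{g_0>1\}}\big),\qquad\mathcal H_m(f_0,B_{m^8+1})\le C\big(m^{25/2}\delta+m^{-\nu}\big).
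\]
So Proposition \ref{prop:short} applies to $f$ with $\varepsilon=0$ and $M=\delta^{-1/13}$. It applies to $g$ with $M=\infty$. Since $\lambda_M\ge M^{2/3}$, the condition $\mu(t)\le\lambda_M$ holds for $t>t_\delta:=C\delta^{1/20}$. Using Theorem \ref{thm:reg} for $t\ge t_0$, we obtain
\[
\|f_t\|_\infty^{|\gamma|/3}+\|g_t\|_\infty^{|\gamma|/3}\le Ct^{-4/(4+\nu)}\qquad\text{for }t_\delta<t\le T .
\]
Hence $\int_{t_\delta}^T\Gamma\le C$, uniformly in $\delta$. For $t\le t_\delta$, \eqref{eq:holder} gives $W_2(f_t,g_t)\le\delta^{1/2}+Ct_\delta^{1/4}\le C\delta^{1/80}$. Theorem \ref{thm:F} on $[t_\delta,T]$ proves \eqref{eq:stab}. The argument includes the case $\delta=0$, where $M=\infty$ and $t_\delta=0$.
\end{proof}

\subsection{Critical data}

For critical data, Proposition \ref{prop:short} only gives $\|f_t\|_\infty\le\kappa/t$ with $\kappa$ small. This is not integrable, so Theorem \ref{thm:F} does not apply from $t=0$. We use instead a negative Sobolev norm, in the spirit of \cite{GuSun,HJL}. We show that the difference of two solutions vanishes at a fixed algebraic rate at $t=0$, and that it can only grow at a small algebraic rate.

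\begin{proof}[Proof of Theorem \ref{thm:main}(iii)]
Let $f_0=g_0$ satisfy \eqref{eq:crit}. We work with small times. How small may depend on $f_0$, but the constants $C$ depend only on $\Lambda$. Steps 1 and 2 apply to both $f$ and $g$.

\textit{Step 1: bounds near $t=0$.} We have $\beta_m(y)=\int_m^\infty(y-n)_+\frac{dn}n$ and $(y-n)_+\le y^2/(y+n)$. Thus $\mathcal H_m(f_0,\R^3)\le2\varepsilon_*$ for large $m$. Proposition \ref{prop:short} applies with $\varepsilon=2\varepsilon_*$, $\nu=\frac12$, $M=\infty$ and some $K$. For $\varepsilon_*$ and $t$ small, it gives
\begin{equation}\label{eq:kappa}
\|f_t\|_\infty\le\kappa/t,\qquad\kappa=C\varepsilon_*^{1/4}\le1 .
\end{equation}
Since $f_t$ has unit mass, $\|A[f_t]\|_\infty\le Ct^{-1/3}$ and $\|b[f_t]\|_\infty\le Ct^{-2/3}$.

For $t>0$, $f$ is a bounded classical solution. Let $\beta$ be smooth and convex with $\beta(0)=\beta'(0)=0$, and let $0\le\omega\in C_b^2$. Writing $A=A[f]$, we have
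\begin{multline}\label{eq:renorm}
\frac d{dt}\int\omega\beta(f)+\int\omega\beta''(f)\,\nabla f\cdot A\nabla f\\
=\int\beta(f)\big(A:\nabla^2\omega+2b[f]\cdot\nabla\omega\big)+8\pi\int\omega f\big(f\beta'(f)-\beta(f)\big).
\end{multline}
This is an integration by parts for compactly supported $\omega$. It extends to $C^2_b$ by truncation, because $f\in L^1\cap L^\infty$.

Fix $t$ and take $\beta(y)=y^2/(y+m)$ with $m=1/t$. Then $y(y\beta'-\beta)\le m\beta$. Take $\omega=(\jap{v}^{-2}+n^{-1})^{-9/4}$, for which $|\nabla\omega|+|\nabla^2\omega|\le C\omega$ uniformly in $n$. Gronwall's lemma gives $\int\omega\beta(f_t)\le C\int\omega\beta(f_s)$ for $0<s<t$.

Moreover, $f_s\to f_0$ in $L^1$ as $s\to0$. Indeed, by Pinsker's inequality and $H(f_s)\le H(f_0)$,
\[
\tfrac14\|f_s-f_0\|_1^2\le2H(f_0)-2H\big(\tfrac12(f_s+f_0)\big),
\]
and $H$ is weakly lower semicontinuous on $\PL$. Let $s\to0$ and then $n\to\infty$. Since $f_t\le m$, we have $\beta(f_t)\ge f_t^2/(2m)$, so \eqref{eq:crit} yields
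\begin{equation}\label{eq:L2}
\int\jap{v}^{9/2}f_t^2\le Ct^{-1/2}.
\end{equation}

\textit{Step 2: the flux.} Use \eqref{eq:renorm} with $\omega=1$ and $\beta(y)=y^2$. By \eqref{eq:kappa} and \eqref{eq:L2}, $\int_t^{2t}\!\int\nabla f\cdot A\nabla f\le Ct^{-1/2}$. With the bounds on $A$ and $b[f]$, this gives $\int_t^{2t}\|J\|_2^2\le Ct^{-5/6}$. Cauchy--Schwarz and a dyadic sum then yield
\begin{equation}\label{eq:J2}
\int_0^t\|J\|_2\le Ct^{1/12}.
\end{equation}

\textit{Step 3: the difference.} Let $h=f-g$ and $V=\nabla(-\Delta)^{-1}h$. For $t>0$ we have $h\in L^1\cap L^\infty$, so $V\in H^1$. Since $h_s=\nabla\cdot\int_0^s(J_f-J_g)$, \eqref{eq:J2} gives $\|V_s\|_2\le Cs^{1/12}$. Writing $J_f=\nabla\cdot(A[f]f)-2b[f]f$, we get
\begin{align*}
\frac12\frac d{dt}\|V\|_2^2&=-\int(J_f-J_g)\cdot V\\
&=\int h\big(A[f]:\nabla V+2b[f]\cdot V\big)+\int g\big(A[h]:\nabla V+2b[h]\cdot V\big).
\end{align*}
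The matrix $A=A[f]$ is bounded and Lipschitz, with $|\nabla A|+|b[f]|\le C\Theta$, where $\Theta=|\cdot|^{-2}*f$. Since $h=-\nabla\cdot V$ and $V$ is a gradient, two integrations by parts (after mollifying $V$) give
\[
\int hA:\nabla V=-\int A_{ij}\,\partial_iV_n\,\partial_jV_n+\int V_n\big(\partial_nA_{ij}\,\partial_iV_j-b_j[f]\,\partial_jV_n\big).
\]
By \eqref{eq:ell}, the first term on the right is at most $-c_0\int\jap{v}^{-3}|\nabla V|^2$. Also $b[h]=8\pi V$. The Fourier transform of $a$ is $8\pi\,\xi\otimes\xi/|\xi|^4$, so $\|A[h]\|_6\le C\|\nabla A[h]\|_2\le C\|V\|_2$. Young's inequality now gives
\[
\frac d{dt}\|V\|_2^2\le C\left(\|\jap{v}^{3/2}\Theta\|_\infty^2+\|\jap{v}^{3/2}g\|_3^2+\|g\|_\infty\right)\|V\|_2^2 .
\]
Split the integral defining $\Theta$ at $|z|=\jap{v}/2$, and use $\||\cdot|^{-2}*\phi\|_\infty\le C\|\phi\|_\infty^{1/3}\|\phi\|_2^{2/3}$ for the inner part. By \eqref{eq:kappa} and \eqref{eq:L2},
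\[
\|\jap{v}^{3/2}\Theta\|_\infty\le C+C\Big(\|f\|_\infty\int\jap{v}^{9/2}f^2\Big)^{1/3}\le C+C\kappa^{1/3}t^{-1/2}.
\]
Likewise $\|\jap{v}^{3/2}g\|_3\le C\kappa^{1/3}t^{-1/2}$. Therefore $\frac d{dt}\|V\|_2^2\le C(1+\kappa^{2/3}/t)\|V\|_2^2$, and for $0<s<t$,
\[
\|V_t\|_2^2\le C\,(t/s)^{C\kappa^{2/3}}s^{1/6}.
\]
Choose $\varepsilon_*$ so that $C\kappa^{2/3}<\frac16$, and let $s\to0$. Then $f_t=g_t$ for small $t$, and hence on $[0,T]$ by Theorem \ref{thm:reg}.
\end{proof}

\appendix

\section{Proof of the Faber--Krahn inequality}\label{app:FK}

We prove Lemma \ref{lem:FK}. Write $\lambda=\lambda_m$ and $\mathcal A=\nabla\varphi\cdot A[f\wedge m]\nabla\varphi$. For $\rho\in\{1,2,4,\dots\}$, set
\[
w=\big(\theta\rho^{\gamma+2}/\lambda\big)^{1/2}\le\theta^{1/2}.
\]
By the definition of $k$, we have $\frac m\lambda w^{\gamma+6}=\theta^{(\gamma+6)/2}\rho^{-k}m^{-1-k/3}$. Since $\gamma\le-2$, we also have $\frac m\lambda w^{\gamma+3}=(m^{1/3}w)^{\gamma+3}\le1$. The hypothesis on $E$ therefore gives
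\begin{equation}\label{eq:vol}
|E\cap\{\jap{v}\ge\rho\}|\le\theta^3\rho^{-k}m^{-1-k/3}\le\theta\,\frac m\lambda\,w^{\gamma+6}\le\theta w^3 .
\end{equation}
We cover $\R^3$, with bounded overlap, by cells $Q$ for which
\begin{equation}\label{eq:cell}
\int_Q\varphi^2\le C\frac\theta\lambda\int_Q\mathcal A .
\end{equation}
Summing over the cells proves the lemma.

\textit{Step 1: the cells.} Cover $B_1$ by balls of radius $w$, taking $\rho=1$. By \eqref{eq:vol}, $\varphi$ vanishes on half of each ball. Poincar\'e's inequality and \eqref{eq:ell} give \eqref{eq:cell}.

Cover each shell $\{\rho\le|v|\le2\rho\}$ by cells $Q=\{r\sigma:r\in I,\ \sigma\in\Sigma\}$. Here $I\subset[\rho,2\rho]$ is an interval of length $w$, and $\Sigma\subset\mathbb S^2$ is a geodesic disc of radius $w/\rho$. Fix such a cell. Call $r\in I$ \emph{full} if $E$ covers more than half of the slice $r\Sigma$. Let $h$ be the measure of the set of full radii, and let $Q_0$ be the union of the other slices. By \eqref{eq:vol}, for $\theta_0$ small,
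\begin{equation}\label{eq:h}
h\le C\theta\,\frac m\lambda\,w^{\gamma+4}\le C\theta w\le w/2 .
\end{equation}

\textit{Step 2: slices that are not full.} On such a slice, $\varphi$ vanishes on at least half of the area. The two-dimensional Poincar\'e inequality and \eqref{eq:ell} give
\[
\int_{Q_0}\varphi^2\le Cw^2\int_Q\frac{|v\times\nabla\varphi|^2}{|v|^2}\le Cw^2\rho^{-\gamma-2}\int_Q\mathcal A=C\frac\theta\lambda\int_Q\mathcal A .
\]
If $h=0$, this is \eqref{eq:cell}.

\textit{Step 3: full slices.} Suppose that $h>0$. Cut $I$ into intervals of length between $2h$ and $4h$. In each of them, at least half of the radii are not full. Poincar\'e's inequality along rays gives
\begin{equation}\label{eq:ray}
\int_Q\varphi^2\le C\int_{Q_0}\varphi^2+Ch^2\int_Q|\nabla\varphi|^2 .
\end{equation}
Let $v\in Q$ and $|\xi|=1$. We have $\xi\cdot a(v-v')\xi=|z|^\gamma\dist(v',v+\R\xi)^2$. For $\epsilon\in(0,1)$, the points of $Q$ within distance $\epsilon w$ of the line $v+\R\xi$ can be covered by $C/\epsilon$ balls of radius $2\epsilon w$. They thus occupy an area at most $C\epsilon w^2$ of each slice. For a small absolute $\epsilon$, it follows that a quarter of each full slice consists of points $v'\in E$ with $\xi\cdot a(v-v')\xi\ge c_0w^{\gamma+2}$. Since $f\wedge m=m$ on $E$,
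\[
A[f\wedge m]\ge c_0\,m\,h\,w^{\gamma+4}\Id\qquad\text{on }Q .
\]
By \eqref{eq:h},
\[
h^2\int_Q|\nabla\varphi|^2\le\frac{Ch}{mw^{\gamma+4}}\int_Q\mathcal A\le C\frac\theta\lambda\int_Q\mathcal A .
\]
Together with \eqref{eq:ray} and Step 2, this proves \eqref{eq:cell}.\qed

\section{Comparison with logarithmic bounds}\label{app:compare}

Let $\gamma\le-2$, and let $g>0$ be a classical solution satisfying the Hessian and moment hypotheses of \cite[Theorem 1.1]{Tabary}. With the propagation of moments \cite[Lemma 2.1]{Tabary}, these give $\zeta\ge0$ and a function $1\le K\in L^2(0,T)$ such that
\[
|\nabla^2\ln g_t|\le K(t)\jap{v}^\zeta,\qquad\sup_{t\le T}\int\jap{v}^{2\zeta+2}g_t<\infty .
\]
We check that \eqref{eq:sub} holds with $p=2$. Constants may depend on $g$ and $T$.

Apply Taylor's formula and Jensen's inequality to $\ln g_t$ on the ball of center $v$ and radius $\varrho=(K\jap{v}^\zeta)^{-1/2}$. This gives
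\[
g_t(v)\le C\varrho^{-3}\int_{B(v,1)}g_t\le CK^{3/2}\jap{v}^{-\zeta/2}.
\]
Consequently,
\[
|A[g](v)|\le C+C\|g\|_{L^\infty(B(v,1))}^{1/3}\|g\|_{L^1(B(v,1))}^{2/3}\le C\big(1+K^{1/2}\jap{v}^{-\zeta}\big).
\]
The equation then yields $\partial_t\ln g\ge A[g]:\nabla^2\ln g\ge-C(K\jap{v}^\zeta+K^{3/2})$.

Given $v$, choose $t\le T\jap{v}^{-2\zeta}$ with $K(t)\le C\jap{v}^\zeta$, which is possible by Chebyshev's inequality. Since $\int_0^t(K\jap{v}^\zeta+K^{3/2})\le C$, we obtain $g_0(v)\le Cg_t(v)\le C\jap{v}^\zeta$. Hence
\[
\int\jap{v}^{3/2}g_0^2\le C\int\jap{v}^{\zeta+3/2}g_0<\infty .
\]

\begin{thebibliography}{99}
\bibitem{ABDL} R. Alonso, V. Bagland, L. Desvillettes and B. Lods, A priori estimates for solutions to Landau equation under Prodi--Serrin like criteria, \emph{Arch. Ration. Mech. Anal.} 248 (2024), 42.
\bibitem{AGS} L. Ambrosio, N. Gigli and G. Savar\'e, \emph{Gradient Flows in Metric Spaces and in the Space of Probability Measures}, 2nd ed., Birkh\"auser, 2008.
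\bibitem{CDDW} J. A. Carrillo, M. G. Delgadino, L. Desvillettes and J. Wu, The Landau equation as a gradient flow, \emph{Anal. PDE} 17 (2024).
\bibitem{CG} J.-L. Chern and M. Gualdani, Uniqueness of higher integrable solution to the Landau equation with Coulomb interactions, arXiv:1910.06216.
\bibitem{Desv} L. Desvillettes, Entropy dissipation estimates for the Landau equation in the Coulomb case and applications, \emph{J. Funct. Anal.} 269 (2015), 1359--1403.
\bibitem{DGGL} L. Desvillettes, W. Golding, M. Gualdani and A. Loher, Production of the Fisher information for the Landau--Coulomb equation with $L^1$ initial data, arXiv:2410.10765.
\bibitem{DH} M. H. Duong and Z. He, Gradient flow approach to Landau equation: a cross-product structure, arXiv:2609.07466.
\bibitem{Fournier} N. Fournier, Uniqueness of bounded solutions for the homogeneous Landau equation with a Coulomb potential, \emph{Comm. Math. Phys.} 299 (2010), 765--782.
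\bibitem{FG} N. Fournier and H. Gu\'erin, Well-posedness of the spatially homogeneous Landau equation for soft potentials, \emph{J. Funct. Anal.} 256 (2009), 2542--2560.
\bibitem{GGL} W. Golding, M. Gualdani and A. Loher, Global smooth solutions to the Landau--Coulomb equation in $L^{3/2}$, \emph{Arch. Ration. Mech. Anal.} (2025).
\bibitem{GGIV} F. Golse, M. Gualdani, C. Imbert and A. Vasseur, Partial regularity in time for the space homogeneous Landau equation with Coulomb potential, arXiv:1906.02841.
\bibitem{GIJV} F. Golse, C. Imbert, S. Ji and A. Vasseur, Local regularity for the space-homogeneous Landau equation with very soft potentials, arXiv:2206.05155.
\bibitem{GuSun} M. Gualdani and W. Sun, Uniqueness for the homogeneous Landau--Coulomb equation in $L^{3/2}$, preprint.
\bibitem{GS} N. Guillen and L. Silvestre, The Landau equation does not blow up, \emph{Acta Math.} 234 (2025); arXiv:2311.09420.
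\bibitem{HJL} L.-B. He, J. Ji and Y. Luo, Existence, uniqueness and smoothing estimates for spatially homogeneous Landau--Coulomb equation in $H^{-1/2}$ space with polynomial tail, arXiv:2412.07287.
\bibitem{Ji} S. Ji, Dissipation estimates of the Fisher information for the Landau equation, arXiv:2410.09035.
\bibitem{LSU} O. A. Ladyzhenskaya, V. A. Solonnikov and N. N. Ural'tseva, \emph{Linear and Quasi-linear Equations of Parabolic Type}, American Mathematical Society, 1968.
\bibitem{Tabary} C. Tabary, Weak-strong uniqueness for the Landau equation by a relative entropy method, arXiv:2505.21120.
\bibitem{Villani} C. Villani, On a new class of weak solutions to the spatially homogeneous Boltzmann and Landau equations, \emph{Arch. Ration. Mech. Anal.} 143 (1998), 273--307.
\bibitem{Xu} L. Xu, Macroscopic $L^\infty$ bounds for the homogeneous Landau--Coulomb equation, arXiv:2611.17000.
\end{thebibliography}

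\end{document}
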